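\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{example}[theorem]{\indent\sc Example}
\numberwithin{equation}{section}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Jac}{\operatorname{Jac}}

\begin{document}

\title[$L^2$ estimates and the Jonsson--Musta\c{t}\u{a} conjecture]
{$L^2$ estimates for Griffiths positive singular Hermitian metrics and the Jonsson--Musta\c{t}\u{a} conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

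\subjclass[2020]{Primary 32W05; Secondary 32U25, 14F18, 13A18.}
\keywords{Singular Hermitian metrics on vector bundles, $L^2$ estimates, quasi-monomial valuations.}

\begin{abstract}
H\"ormander's existence theorem for $(n,1)$-forms can fail, even locally, for a Griffiths semi-positive singular Hermitian metric. We prove that every such metric nevertheless satisfies a Sobolev inequality for $\dbar$, in any dimension and rank and with no assumption on the singularities. In particular, $\dbar$ on sections has closed range on compact manifolds. The main tool is a criterion for a valuation to be quasi-monomial. It also proves the strong form of the Jonsson--Musta\c{t}\u{a} conjecture: every valuation computing a log canonical threshold is quasi-monomial.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the $\dbar$-operator on a holomorphic vector bundle with a singular Hermitian metric. The basic positivity condition for such metrics is Griffiths semi-positivity (\cite{BP}, \cite{Rau}). From its strict form, Inayama \cite{Ina} derived two $L^2$ estimates on projective $n$-folds. One is for $(n,n)$-forms with values in the bundle $E$, and the other is for $(n,q)$-forms with values in $E\otimes\det E$. Matsumura \cite{Mat} showed that the optimal estimate in top degree characterizes Griffiths semi-positivity.

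When $n\ge2$, these results do not cover the equation $\dbar g=f$ for a section $g$ of $K_X\otimes E$. The optimal estimate for this equation characterizes Nakano semi-positivity of smooth metrics \cite{DNWZ}, so it is not available. Elliptic theory does not apply either, because the metric is unbounded. We show that an estimate holds all the same. Let $X$ be an $n$-dimensional complex manifold with a Hermitian form $\omega$, and let $E\to X$ be a holomorphic vector bundle of rank $r$.

\begin{theorem}\label{thm1}
Let $h$ be a Griffiths semi-positive singular Hermitian metric on $E$, and let $X_0\subset X$ be compact. There exist $p>2$ and $C>0$ such that
$$
\Bigl(\int_{X_0}|u|_h^p\,dV_\omega\Bigr)^{2/p}\le C\int_X\bigl(|u|^2_h+|\dbar u|^2_{h,\omega}\bigr)dV_\omega
$$
for every locally integrable section $u$ of $E$ for which the right-hand side is finite.
\end{theorem}

For $r=1$ and holomorphic $u$, this amounts to the strong openness theorem of Guan and Zhou \cite{GZ}, which we use. That theorem was extended to Nakano semi-positive metrics in \cite{LXYZ}. For general $u$, Theorem \ref{thm1} has the following consequence.

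\begin{corollary}\label{cor1}
Let $X$ be compact and let $h$ be as above. Then
$\dbar\colon L^2_{(n,0)}(X,E,h)\to L^2_{(n,1)}(X,E,h,\omega)$
has closed range, and $\dbar^*\dbar$ has compact resolvent. Moreover, there exist $p>2$ and $C>0$ such that every $L^2$ form $f$ of type $(n,1)$ orthogonal to $\ker\dbar^*$ admits a solution of
$$
\dbar g=f,\qquad \Bigl(\int_X|g|^p_{h,\omega}\,dV_\omega\Bigr)^{2/p}\le C\int_X|f|^2_{h,\omega}\,dV_\omega .
$$
\end{corollary}

If Theorem \ref{thm1} failed, a sequence of sections would concentrate along a valuation. The main point is to prove that this valuation is quasi-monomial. Let $k$ be a field of characteristic zero. For real valuations $v,w$ of $k(z_1,\dots,z_n)$ that are trivial on $k$, let $A(v)$ be the log discrepancy (see Section \ref{prelim}), and put
$$
d(v,w)=\sup_{f\in k[z]\setminus k}\frac{|v(f)-w(f)|}{\deg f}.
$$
This is an affine version of the distance $d_\infty$ of \cite{BJ}.

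\begin{theorem}\label{thm2}
Suppose that $A(v)<\infty$, and that there is a constant $C$ such that
$$
A(w)\ge A(v)-C\,d(v,w)
$$
whenever $d(v,w)$ is sufficiently small. Then $v$ is quasi-monomial.
\end{theorem}

This criterion settles the strong form of a conjecture of Jonsson and Musta\c{t}\u{a} \cite[Conjecture 7.4]{JM1}.

\begin{corollary}\label{cor2}
Let $Y$ be a smooth variety in characteristic zero, or more generally a connected, separated, regular, excellent $\mathbb{Q}$-scheme. Let $\mathfrak a_\bullet$ be a graded sequence of ideals on $Y$, and let $\mathfrak q$ be a nonzero ideal such that
$$
\operatorname{lct}^{\mathfrak q}(\mathfrak a_\bullet)=\inf_v\frac{A(v)+v(\mathfrak q)}{v(\mathfrak a_\bullet)}<\infty .
$$
Then every nontrivial valuation attaining the infimum is quasi-monomial.
\end{corollary}

Corollary \ref{cor2} was known in dimension two (\cite{JM1}, after \cite{FJ}). For $\mathfrak q=\mathcal O_Y$, and also on klt pairs, Xu \cite{Xu} proved the weak form of the conjecture, namely that \emph{some} quasi-monomial valuation attains the infimum. His proof uses the boundedness of complements. Ours is an induction on the number of variables by means of resultants. The idea of deducing openness statements from quasi-monomiality comes from \cite{FJ} and \cite{JM2}.

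The orthogonality condition in Corollary \ref{cor1} is not merely a global one, as the next example shows.

\begin{example}\label{ex}
On the trivial bundle of rank two over $\C^3$, there are a Griffiths semi-positive singular Hermitian metric $h$ and a $\dbar$-closed $(0,1)$-form $f\in L^2_{loc}(h)$ such that $\dbar g=f$ has no solution in $L^2(h)$ on any neighborhood of the origin.
\end{example}

Our proof gives no explicit values of $p$ and $C$, and we do not treat forms of higher degree.

Section \ref{prelim} collects the facts on metrics and valuations that we need. Section \ref{line} studies how a valuation extends when one variable is adjoined. We prove Theorem \ref{thm2} and Corollary \ref{cor2} in Section \ref{proof2}, and the remaining statements in Section \ref{proof1}.

\section{Singular Hermitian metrics and valuations}\label{prelim}

\subsection{Singular Hermitian metrics}
A \emph{singular Hermitian metric} is a measurable family of Hermitian forms on the fibers that is finite and positive definite almost everywhere. It is \emph{Griffiths semi-negative} if the logarithm of the norm of every local holomorphic section is plurisubharmonic (psh). It is \emph{Griffiths semi-positive} if its dual is Griffiths semi-negative. A semi-negative metric is locally a decreasing limit of smooth semi-negative metrics \cite[Proposition 3.1]{BP}. Hence it is locally bounded, its exterior powers are semi-negative, and the logarithm of its norm is psh on the total space.

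Psh functions are assumed not to be identically $-\infty$. We write $\I(\varphi)$ for the ideal of germs $g$ at $0$ such that $|g|^2e^{-2\varphi}$ is integrable, and $|\I(\varphi)|=\max|g_i|$ for a finite set of generators $g_i$. Besides H\"ormander's estimate for scalar weights, we use the following facts (see \cite{Dem}).
\begin{itemize}
\item[(A1)] For small $\sigma>0$, the function $e^{-\sigma\varphi}$ is integrable near $0$, and $\I((1+\sigma)\varphi)=\I(\varphi)$ \cite{GZ}.
\item[(A2)] Let $\varphi$ be psh on a neighborhood $U$ of $0$. On a fixed smaller neighborhood, all $F\in\mathcal O(U)$ satisfy $|F|\le C\|Fe^{-\varphi}\|_{L^2(U)}|\I(\varphi)|$. This follows from coherence and the open mapping theorem.
\item[(A3)] (Ohsawa--Takegoshi) A holomorphic function on an affine slice of a bounded pseudoconvex domain extends to the domain with a uniform bound in $L^2(e^{-2\varphi})$. Together with (A2), this gives $e^{\varphi}\le C|\I(\varphi)|$ near $0$.
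\end{itemize}

The next lemma is a form of Demailly's approximation.

\begin{lemma}\label{demailly}
Let $\Psi$ be either a psh germ at $0\in\C^n$, in which case put $\ell=0$, or the function $\Psi(x,a)=\log\|a\|_x$ for a Griffiths semi-negative metric on the trivial bundle of rank $\ell$. For each $m>\ell$ there are a constant $C_m$ and an integrable function $\chi_m(x)$ such that, near $0\in\C^{n+\ell}$,
$$
C_m^{-1}e^{m\Psi}\le|\I(m\Psi)|\le\chi_m^{1/2}e^{(m-\ell)\Psi}.
$$
\end{lemma}

\begin{proof}
The first inequality is (A3). If $\ell=0$, take $\chi_m=|\I(m\Psi)|^2e^{-2m\Psi}$. If $\ell>0$, take a large multiple of the integral of this function over a small ball in the variable $a$. Then apply the mean value inequality on the Euclidean ball with center $a$ and radius $\|a\|_x$, on which $e^\Psi\le C\|a\|_x$.
\end{proof}

\subsection{Valuations}
All valuations are real and trivial on a ground field $k$ of characteristic zero. We extend them to algebraic closures without changing notation. A valuation of a function field is \emph{quasi-monomial} if it is monomial in a regular system of parameters at some point of a smooth model. The weights can then be taken linearly independent over $\mathbb Q$. Equivalently, the rational rank and the residual transcendence degree add up to the transcendence degree of the field (\cite{ELS}, \cite[Section 3]{JM1}).

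Let $w'$ be a valuation of a field $K$, let $a\in\overline K$, and let $b\in\mathbb R$. For $f=f_0\prod_c(T-c)\in\overline K[T]$, put
$$
[w',a,b](f)=\min_j\bigl(w'(f^{(j)}(a))+jb\bigr)=w'(f_0)+\sum_c\min\{w'(a-c),b\}.
$$
This is a valuation. Roots are always counted with multiplicity. If $w'(a-a_1)\ge e$, then
\begin{equation}\label{move}
\bigl|[w',a,b](f)-[w',a_1,b](f)\bigr|\le\max\{b-e,0\}\deg_Tf .
\end{equation}
Given a valuation $v$ of $K(T)$, we write $v'=v|_K$ and
$$
\beta(v)=\sup_{a\in\overline K}v(T-a),\qquad D_b=\{a\in\overline K: v(T-a)\ge b\}.
$$
For $b<\beta(v)$, put $v_b=[v',a,b]$ with any $a\in D_b$. Then $\beta(v_b)=b$, and $v_b\to v$ pointwise as $b\to\beta(v)$. If the supremum is attained at $a$, then $v=[v',a,\beta(v)]$, and in that case $v$ is quasi-monomial if $v'$ is.

Now let $L$ be a finite extension of $k(z_1,\dots,z_n)$, and put $dz=dz_1\wedge\dots\wedge dz_n$. Consider pairs $(Y,D)$, where $Y$ is a smooth projective model of $L$ and $D$ is a simple normal crossing divisor containing the support of $\operatorname{div}(dz)$. The \emph{log discrepancy} of a valuation $w$ of $L$ is
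$$
A(w)=\sup_{(Y,D)}w\bigl(\operatorname{div}(dz)+D\bigr)\in(-\infty,\infty].
$$
If $w$ is monomial with respect to $(Y,D)$, this pair attains the supremum. For valuations centered on $\mathbb A^n_k$, this is the definition in \cite[Section 5]{JM1}. The log discrepancy is defined there on every regular excellent $\mathbb Q$-scheme, and \cite[Sections 3 and 5]{JM1} also gives the following fact.
\begin{itemize}
\item[(V)] An excellent regular local $\mathbb Q$-algebra and its completion have the same valuations of finite log discrepancy centered at the closed point. This identification preserves $A$ and quasi-monomiality.
\end{itemize}

The next description of $A$ is due to Temkin \cite{Tem}. We include a proof.

\begin{lemma}\label{temkin}
{\rm(1)} We have
$$
A(w)=\sup\Bigl\{\sum_{i=1}^nw(f_i)-w\bigl(\Jac(f_1,\dots,f_n)\bigr)\Bigr\},
$$
where the $f_i$ have nonzero Jacobian with respect to $z$ and range either over $L$ or over $\overline L$. In particular, $A$ is lower semicontinuous and is unchanged by algebraic extensions.

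{\rm(2)} For $K=k(z_1,\dots,z_{n-1})$ and $T=z_n$, we have $A(w)=A(w')+\beta(w)$.
\end{lemma}

\begin{proof}
(1) The expression in braces is $w(dz/\Omega_f)$, where $\Omega_f=\bigwedge df_i/f_i$. At the center of $w$, the bundle $K_Y+D$ has a generator $\Omega$ of this form with $f_i\in L$, and $w(dz/\Omega)=w(\operatorname{div}(dz)+D)$. Conversely, let $f_i\in\overline L$. Choose $(Y,D)$ so that, over $Y\setminus D$, the normalization of $Y$ in $L(f_1,\dots,f_n)$ is \'etale and the $f_i$ are units. Over a neighborhood of the center, $\Omega_f/\Omega$ is then regular in codimension one on the normalization, hence regular. So $w(\Omega_f/\Omega)\ge0$.

(2) Taking $f_n=T-a$ in (1) gives $A(w)\ge A(w')+\beta(w)$. By semicontinuity, it is enough to prove the converse for $w=[w',a,b]$. Fix $f_1,\dots,f_n\in K(T)$. The values of $w$ on the $f_i$ and on their Jacobian are determined by the values of $w'$ on finitely many elements of $K(a)$. Take a pair $(Y',D')$ for $K(a)$ that resolves these elements. Replace $w'$ by the monomial valuation with the same values on the components of $D'$. This keeps the values in question and does not increase $A(w')$. The valuation $w$ becomes monomial on $Y'\times\mathbb P^1$, with coordinate $T-a$ on $\mathbb P^1$, and its log discrepancy is $A(w')+b$.
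\end{proof}

\section{Some properties of extensions of valuations}\label{line}

In this section, $B$ is a finitely generated domain over $k$ with fixed generators, and $K$ is its fraction field. The degree of an element of $B[T]$ is the least degree of a polynomial in the generators and $T$ that represents it. As in the introduction, this defines a distance $d$ between valuations of $K$, and between valuations of $K(T)$.

\begin{definition}
Let $v$ be a valuation of $K(T)$. For $b<\beta(v)$, put
$$
\theta(b)=\sup_{f\in B[T]\setminus k}\frac{\#\{\text{roots of $f$ in $D_b$}\}}{\deg f}\le1 .
$$
We call $v$ \emph{heavy} if $\beta(v)<\infty$ and $\theta:=\inf_{b<\beta(v)}\theta(b)>0$.
\end{definition}

We will show that a heavy valuation can follow any perturbation of its restriction to $K$. The tool is the following estimate for Newton polygons.

\begin{lemma}\label{resultant}
Let $f,g_1,\dots,g_l\in B[T]$ be nonzero, let $b_i\in\mathbb R$, and let $p_i\in\mathbb Q$. Let $\Sigma_N(w')$ be the sum of the $N$ largest values of
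$\sum_ip_i[w',a,b_i](g_i)$
as $a$ runs over the roots of $f$. Then
$$
|\Sigma_N(v')-\Sigma_N(w')|\le4\,d(v',w')\deg f\sum_i|p_i|\deg g_i .
$$
\end{lemma}

\begin{proof}
We may assume that $p_i\in\mathbb Z$. Put $m=\deg f$ and $\mu=\sum|p_i|\deg g_i$. Adjoin variables $S_i$, and extend both valuations monomially by giving $S_i$ the value $b_i$. Write $\prod g_i(T+S_i)^{p_i}=G_+/G_-$, separating positive and negative exponents. The values in question are the valuations of the roots of
$$
\operatorname{Res}_T(f,\;\xi G_--G_+)\in B[S][\xi]
$$
as a polynomial in $\xi$. By Sylvester's formula, its coefficients in $B$ have degree at most $2m\mu$. So its Newton polygons for $v'$ and $w'$ differ by at most $2m\mu\,d(v',w')$ at every point. Finally, $\Sigma_N$ is the difference between the ordinates of the polygon at $0$ and at $N$.
\end{proof}

\begin{proposition}\label{lift}
Let $v$ be heavy. There is a constant $C$ such that every valuation $w'$ of $K$ with $d(v',w')<\infty$ has an extension $w$ to $K(T)$ satisfying
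$$
d(v,w)\le C\,d(v',w'),\qquad\beta(w)\le\beta(v).
$$
\end{proposition}

\begin{proof}
We first make some choices that do not depend on $w'$. Write $\beta=\beta(v)$. Fix $b_1<b_0<\beta$ with $\theta(b_1)\le\frac54\theta$, a rational number $\lambda\in(0,\theta/2]$, an integer $M\ge2(\beta-b_1)/(b_0-b_1)$, and a point $a_0\in D_{b_0}$.

Let $\mathcal G\subset\operatorname{Gal}(\overline K/K)$ be the decomposition group of $v'$. Its fixed field is the henselization, in which $K$ is dense. By continuity of roots, there is a polynomial $P\in B[T]$ whose roots correspond to the $\mathcal G$-conjugates of $a_0$ and differ from them by elements of value greater than $b_0$.

Let $\delta=d(v',w')$. We may assume that $\delta>0$. Choose $b\in(b_0,\beta)$ with $\beta-b\le\delta$, and $f\in B[T]$ of some degree $m$ with $N\ge\frac78\theta m$ roots in $D_b$. Then $f$ has at most $\frac38\theta m$ roots in $D_{b_1}\setminus D_b$. For $g\in B[T]\setminus k$ and $b'\le b$, define
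\begin{align*}
\sigma_{w'}(a)&=\frac{[w',a,b](f)-v_b(f)}{m}+M\bigl([w',a,b_0](P)-v_{b_0}(P)\bigr),\\
\tau^{g,b'}_{w'}(a)&=\frac{[w',a,b'](g)-v_{b'}(g)}{\deg g}.
\end{align*}

\emph{Step 1. For all $a\in\overline K$, we have $\sigma_{v'}(a)+\lambda|\tau^{g,b'}_{v'}(a)|\le0$.}

Both terms are $\mathcal G$-invariant. So we may assume that $v'(a-a_0)\ge v'(a-\gamma a_0)$ for all $\gamma\in\mathcal G$. Then $v'(a-\gamma a_0)\le v'(a_0-\gamma a_0)$, and therefore
$$
[v',a,b_0](P)-v_{b_0}(P)\le-\max\{b_0-v'(a-a_0),0\}.
$$
Put $e=\min\{v(T-a),b\}$. By \eqref{move}, $|\tau^{g,b'}_{v'}(a)|\le b-e$.

Suppose that $e\ge b_1$. Each root of $f$ in $D_b$ contributes $-(b-e)$ to $[v',a,b](f)-v_b(f)$. Each root in $D_{b_1}\setminus D_b$ contributes at most $b-e$, and the other roots contribute nothing. Hence $\sigma_{v'}(a)\le-\frac\theta2(b-e)$.

If $e<b_1$, then $v'(a-a_0)=e$, and $\sigma_{v'}(a)\le(b-e)-M(b_0-e)\le-(b-e)$. This completes Step 1.

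\emph{Step 2. We find a large cluster of roots of $f$ for $w'$.}

We now omit the subscript $w'$. By Step 1 and Lemma \ref{resultant}, every collection $I$ of roots of $f$ satisfies
\begin{equation}\label{sum}
\sum_{a\in I}\bigl(\sigma(a)\pm\lambda\tau^{g,b'}(a)\bigr)\le C_1m\delta,\qquad C_1=4(2+M\deg P).
\end{equation}
The function $\sigma_{v'}$ vanishes on $D_b$. So the same lemma gives a collection $I_0$ of $N$ roots with $\sum_{I_0}\sigma\ge-C_1m\delta$. Split $I_0$ according to the sign of $\sigma$, or of $\tau^{g,b'}$, and apply \eqref{sum}. We obtain
$$
\sum_{I_0}|\sigma|\le3C_1m\delta,\qquad\lambda\sum_{I_0}|\tau^{g,b'}|\le3C_1m\delta .
$$
Thus for any $L>0$ there is a root $a\in I_0$ such that
$$
|\sigma(a)|+|\tau^{f,b}(a)|+|\tau^{f,b-L\delta}(a)|\le C_2\delta,
$$
where $C_2$ depends only on $C_1$, $\lambda$ and $\theta$. Take $L=3C_2/\theta$. Then
$$
[w',a,b](f)-[w',a,b-L\delta](f)\ge NL\delta-C_2m\delta\ge\tfrac12\theta mL\delta .
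$$
So the collection $I$ of roots $c$ with $w'(c-a)\ge b-L\delta$ has at least $\theta m/2$ members.

\emph{Step 3. The valuation $w=[w',a,b]$ has the required properties.}

By \eqref{move}, every $c\in I$ satisfies $\sigma(c)\ge-C_3\delta$ and $|\tau^{g,b}(c)-\tau^{g,b}(a)|\le L\delta$, where $C_3=C_2+L(1+M\deg P)$. Dividing \eqref{sum} by $\#I$, we get
$$
\lambda|\tau^{g,b}(a)|\le(2C_1/\theta+C_3+\lambda L)\delta
$$
for every $g$. This bounds $d(v_b,w)$. Moreover, $d(v,v_b)\le\beta-b\le\delta$ and $\beta(w)=b$.
\end{proof}

\begin{proposition}\label{attain}
If $v$ is heavy and $v'$ is quasi-monomial, then the supremum defining $\beta(v)$ is attained. In particular, $v$ is quasi-monomial.
\end{proposition}

\begin{proof}
Let $v'$ be monomial in regular parameters $x_1,\dots,x_s$ of a local ring $\mathcal O$, with $\mathbb Q$-independent weights $\alpha^0\in\mathbb R^s_{>0}$. Adjoin to $k$ lifts of a transcendence basis of the residue field of $\mathcal O$, and let $B$ be generated over the new field by the same elements. Degrees do not increase, so $v$ stays heavy. We may therefore assume that $K$ has transcendence degree $s$ and that the residue field of $v'$ is finite over $k$.

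Suppose that the supremum is not attained. The $\mathcal G$-conjugates of $D_b$ are equal or disjoint, and each contains the same number of roots of any $f\in B[T]$. Hence there are at most $1/\theta$ of them. The stabilizers of the $D_b$ decrease as $b$ increases, so they are eventually equal to one subgroup $\mathcal G_1$ of finite index. Its fixed field $F$ is finite over the henselization of $K$.

The average of a $\mathcal G_1$-orbit in $D_b$ lies in $D_b\cap F$. Given $0\neq g\in K[T]$, we can thus choose $a\in F$ closer to $T$ than all roots of $g$. Then $v(g-g(a))>v(g)$. Consequently, the values and residues of $v$ are among those of $F$. So the residue field of $v$ is finite over $k$, and there is an integer $N$ such that
$$
v(g)=\langle\alpha^0,e(g)\rangle,\qquad e(g)\in N^{-1}\mathbb Z^s .
$$

Let $v'_\alpha$ be the monomial valuation with weights $\alpha$ near $\alpha^0$. An element of $B$ of degree $m$, multiplied by the $m$-th power of a fixed element, lies in $\mathcal O$. By B\'ezout's theorem it vanishes there to order $O(m)$. Hence $d(v',v'_\alpha)=O(|\alpha-\alpha^0|)$. Proposition \ref{lift} gives extensions $w_\alpha$ with $d(v,w_\alpha)\le C|\alpha-\alpha^0|$.

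Fix $0\ne g\in B[T]$, and put $y=g^Nx^{-Ne(g)}$. Its residue is nonzero and algebraic over $k$. So $v(Q(y))>0$ for some $Q\in k[\xi]$ with $Q(0)\ne0$. For $\alpha$ close enough to $\alpha^0$, we also have $w_\alpha(Q(y))>0$. This forces $w_\alpha(y)=0$, that is, $w_\alpha(g)=\langle\alpha,e(g)\rangle$. It follows that $|e(g)|\le C\deg g$.

Thus $v$ takes $O(m^s)$ values on the elements of $B[T]$ of degree at most $m$. As the residue field is finite over $k$, these elements span a $k$-vector space of dimension $O(m^s)$. This is impossible, because $K(T)$ has transcendence degree $s+1$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{proof2}

\begin{proof}[\indent\sc Proof of Theorem \ref{thm2}]
We use induction on $n$, the case $n=0$ being trivial. Put $B=k[z_1,\dots,z_{n-1}]$ and $T=z_n$. By Lemma \ref{temkin}, both $A(v')$ and $\beta=\beta(v)$ are finite. For $b$ close to $\beta$,
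$$
\beta-b=A(v)-A(v_b)\le C\,d(v,v_b)\le C\,\theta(b)(\beta-b).
$$
Hence $v$ is heavy. Let $w'$ be close to $v'$, and let $w$ be the extension given by Proposition \ref{lift}. Then
$$
A(w')=A(w)-\beta(w)\ge A(v)-C\,d(v,w)-\beta\ge A(v')-C'd(v',w').
$$
By induction, $v'$ is quasi-monomial. By Proposition \ref{attain}, so is $v$.
\end{proof}

\begin{proof}[\indent\sc Proof of Corollary \ref{cor2}]
Let $v$ attain the infimum $\lambda$. Then $A(v)<\infty$. Identify the completed local ring at the center of $v$ with $k[[z]]$, and let $\mathfrak m$ be its maximal ideal. By (V), we may regard $v$ as a valuation of $k(z)$. Let $w$ satisfy $A(w)<\infty$, with $\delta=d(v,w)$ small. Then $w$ is also centered at $\mathfrak m$.

Fix an integer $N$ with $Nv(\mathfrak m)>2\max\{v(\mathfrak a_\bullet),v(\mathfrak q)\}$. The ideal $\mathfrak a_j+\mathfrak m^{Nj}$ is generated by polynomials of degree at most $Nj$. Therefore $w(\mathfrak a_\bullet)\ge v(\mathfrak a_\bullet)-N\delta$. In the same way, $w(\mathfrak q+\mathfrak m^N)\le v(\mathfrak q)+N\delta$. For small $\delta$ this is less than $w(\mathfrak m^N)$, so $w(\mathfrak q)\le v(\mathfrak q)+N\delta$. Thus
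$$
A(w)\ge\lambda w(\mathfrak a_\bullet)-w(\mathfrak q)\ge A(v)-(\lambda+1)N\delta .
$$
Theorem \ref{thm2} and (V) give the conclusion.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{proof1}

The statement is local. Let $E$ be trivial over a ball $U\subset\C^n$ centered at $0$, with $h^\star\le1$. Put
$$
\phi=\tfrac12\log\det h^\star,\qquad W(u)=|u|_h^2+|\dbar u|^2_h .
$$
Then $\phi$ is psh, and $|u|\le|u|_h\le e^{-\phi}|u|$. It suffices to find $\sigma,t_0>0$ and a neighborhood $U'$ of $0$ such that
$$
\vol\{x\in U':|u|_h>e^t\}\le e^{-(2+\sigma)t}\quad\text{whenever $t\ge t_0$ and }\int_UW(u)\le1 .
$$
Suppose that this is impossible. Then there are sections $u_j$ with $\int_UW(u_j)\le1$, numbers $t_j\ge j$, and sets $S_j\subset\{|x|<1/j\}$ such that
$$
|u_j|_h>e^{t_j}\ \text{on }S_j,\qquad\vol S_j\ge e^{-(2+1/j)t_j}.
$$

We will extract a valuation from these data and show that it is quasi-monomial. Along such a valuation $h$ can be diagonalized, and this reduces the problem to line bundles.

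\begin{lemma}\label{select}
There is a family of triples $(u,t,x)$, with $(u,t)=(u_j,t_j)$ and $x\in S_j$, and an ultrafilter on its index set along which $j\to\infty$, with the following properties. For each linear subspace $\Lambda\neq0$ there are sets $Z\subset S_j\cap(x+\Lambda)$ containing $x$ such that, along the ultrafilter:
\begin{itemize}
\item[(a)] each psh germ $\varphi$ at $0$ satisfies $\varphi=-v(\varphi)t+o(t)$ uniformly on $Z$, for some $v(\varphi)\in[0,\infty)$;
\item[(b)] each integrable function $\chi\ge0$ on $U$ satisfies $\chi\le e^{3t}$ on $Z$ and $\int_{x+\Lambda}\chi\le e^{3t}$;
\item[(c)] $\int_{x+\Lambda}(1+W(u))\le e^{2t+o(t)}\vol Z$.
\end{itemize}
Here volumes and integrals are taken in $U\cap(x+\Lambda)$.
\end{lemma}

\begin{proof}
An index consists of a number $\varepsilon\in(0,1/2)$ and of finite sets of psh germs, of integrable functions, and of subspaces. Indices form a directed set, and we take an ultrafilter containing all its tails.

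Fix an index. For each of its germs $\varphi$, add $e^{-\sigma\varphi}$, cut off near $0$, to its integrable functions, where $\sigma=\sigma(\varphi)$ is as in (A1). Let $\chi$ be $1$ plus the sum of all these functions. Remove from $S_j$ the points where $\chi>e^{3t_j}$. On the rest, each $\varphi/t_j$ stays in a bounded interval that depends only on $\varphi$. So the rest splits into a number of cells, bounded in $j$, on which each $\varphi/t_j$ oscillates by at most $\varepsilon$.

For each cell and each $\Lambda$ in the index, mark the points $x$ for which the intersection of the cell with $x+\Lambda$ has volume less than
$$
e^{-(2+\varepsilon)t_j}\int_{x+\Lambda}(\chi+W(u_j)).
$$
By Fubini's theorem, the removed and marked points have total volume $O(e^{-(2+\varepsilon)t_j})$. For large $j$ this is less than $\vol S_j$. Choose such a $j>1/\varepsilon$ and a remaining point $x$, and let $Z$ be the intersection of its cell with $x+\Lambda$.
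\end{proof}

We may choose $x$ outside any null set. So we can assume that $\dbar$ commutes with the restriction of $u$ to these slices. From now on, all limits are taken along the ultrafilter.

Let $\F$ be the ring of families of complex numbers of size $e^{O(t)}$, modulo those that are $O(e^{-Nt})$ for all $N$. This is Robinson's asymptotic field \cite{LR}. It is algebraically closed and carries the valuation $v(c)=-\lim t^{-1}\log|c|$. Evaluation at $x$ embeds $R=\mathcal O_{\C^n,0}$ in $\F$. By (a), the induced valuation $v$ of $R$ does not change if $x$ is replaced by any family of points of $Z$. By Lemma \ref{demailly} and (b),
\begin{equation}\label{limit}
v(\varphi)=\lim_{m\to\infty}v(\I(m\varphi))/m .
\end{equation}

Put $\mathfrak p=\{g\in R:v(g)>0\}$. If $\mathfrak p=0$, then $v(\phi)=0$. Taking $\Lambda=\C^n$, we find that $|u|\ge e^{t-o(t)}$ on a set of volume at least $e^{-2t-o(t)}$. This contradicts the usual Sobolev inequality. Hence $\mathfrak p\ne0$.

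Choose linear coordinates $(y,z)\in\C^{n-q}\times\C^q$ such that $R/\mathfrak p$ is a finite extension of $\C\{y\}$. Take $\Lambda=\{y=0\}$, and call $x+\Lambda$ \emph{the slice}. The valuation $v$ is trivial on $k_0=\operatorname{Frac}\C\{y\}$. Let $k$ be the algebraic closure of $k_0$ in $\F$, and put $K=k_0(z)$. We write $A(v)$ for the log discrepancy of $v|_K$ over $k_0$.

The ideal $\mathfrak p$ contains Weierstrass polynomials $P_i\in\C\{y\}[z_i]$ for $1\le i\le q$. So each point of $Z$ is exponentially close to one of their common zeros on the slice, and the number of these zeros is bounded. Replace $Z$ by a fixed proportion of it, and move $x$ into this part. We may then assume that
$$
|\zeta|\le e^{-3\eta t}\ \text{on }Z,\qquad\zeta=z-z^0,
$$
for one common zero $z^0\in k^q$ and some $\eta>0$.

\begin{lemma}\label{poly}
Let $\Psi$ be as in Lemma \ref{demailly}, and fix $N>0$. For each $m$ there are finitely many polynomials $G\in k_0[z,a]$ of degree $O(m)$ with the following property. Let $(x',a)$ be a family with $x'$ in the slice, $|\zeta(x')|,|a|\le e^{-\eta t}$, and $\chi_m(x')\le e^{7t}$. Then
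$$
\min\Bigl\{N,\frac1m\min_Gv(G(x',a))\Bigr\}=\min\Bigl\{N,-\lim\frac{\Psi(x',a)}t\Bigr\}+O(1/m),
$$
uniformly in the family.
\end{lemma}

\begin{proof}
Take generators of $\I(m\Psi)$, and put $M=\lceil Nm/\eta\rceil$. Discard their terms of degree at least $M$ in $a$, and take remainders under Weierstrass division by the $P_i^M$. This changes their values by $O(e^{-Nmt})$. Now apply Lemma \ref{demailly}.
\end{proof}

Let $0\ne Q\in\F[\zeta]$. The $k$-span of its coefficients has a basis $(c_l)$ adapted to the filtration by $v$. This means that $v(\sum\lambda_lc_l)=\min_{\lambda_l\ne0}v(c_l)$ for $\lambda_l\in k$. Write $Q=\sum c_lQ_l$ with $Q_l\in k[\zeta]$. For a valuation $w$ of $k(\zeta)$, put $\widetilde w(Q)=\min_l(v(c_l)+w(Q_l))$. Then
\begin{equation}\label{tilde}
\widetilde w(Q)\le v(Q(x))+d(v,w)\deg Q .
\end{equation}

\begin{lemma}\label{volume}
{\rm(1)} We have $0<A(v)\le1$ and $\vol Z\le e^{-2A(v)t+o(t)}$.

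{\rm(2)} Let $w$ be a valuation of $k(\zeta)$ with $A(w)<\infty$, and let $\varepsilon>0$. Given finitely many nonzero $Q\in\F[\zeta]$, there are subsets $Z'$ of the slice with $\vol Z'\ge e^{-2(A(w)+\varepsilon)t}$ on which $|Q|=e^{-\widetilde w(Q)t+o(t)}$ for each $Q$.
\end{lemma}

\begin{proof}
(1) Let $f_1,\dots,f_q\in K$ have Jacobian $J\neq0$. They map $Z$, with bounded multiplicity, into a polydisk with radii $e^{-v(f_i)t+o(t)}$. The change of variables formula gives
$$
\log\vol Z\le-2t\Bigl(\sum v(f_i)-v(J)\Bigr)+o(t).
$$
Lemma \ref{temkin} and (c) now give both upper bounds. Lemma \ref{temkin} also gives $A(v)\ge\sum v(\zeta_i)>0$.

(2) Take a pair $(Y,D)$ that resolves all the $Q_l$. Choose a general closed point of the smallest stratum of $D$ containing the center of $w$, and formal coordinates $\tau$ there adapted to $D$. Give weight $\alpha_i=w(D_i)$ to the coordinates that define components $D_i$, and small positive weights to the others. Truncate the expansion of $\zeta$ in $\tau$ at a high order. We get a polynomial map $\pi$ over $k$ such that the monomial valuation $v_\alpha$ satisfies
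$$
v_\alpha(Q_l\circ\pi)=w(Q_l),\qquad\sum\alpha_i+v_\alpha(\Jac\pi)<A(w)+\varepsilon .
$$
By the choice of the $c_l$, the largest term of $Q\circ\pi$ on the polydisk $\{|\tau_i|\le e^{-\alpha_it}\}$ has size $e^{-\widetilde w(Q)t+o(t)}$. A polynomial of bounded degree is comparable to its largest term outside a subset of arbitrarily small relative volume. Apply this to all the $Q\circ\pi$ and to $\Jac\pi$, and let $Z'$ be the image of the remaining set. The degree of $\pi$ is bounded, so the volume estimate follows.
\end{proof}

Let $s_1,\dots,s_r$ be germs of sections of $E^\star$ that are generically independent. Write $\|\cdot\|$ for the norms induced by $h^\star$, and put
$$
\varphi_i=\log\|s_i\|,\qquad\varphi_0=\log\|s_1\wedge\dots\wedge s_r\|,\qquad\psi=\varphi_0-\sum_{i=1}^r\varphi_i\le0 .
$$
We call $v(\varphi_0)-\sum_{i\ge1}v(\varphi_i)\ge0$ the \emph{defect} of the frame $(s_i)$.

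\begin{lemma}\label{frame}
There are frames of arbitrarily small defect. If $v|_K$ is quasi-monomial, there is a frame of defect zero.
\end{lemma}

\begin{proof}
First consider two generically independent sections $e_1,e_2$ of any Griffiths semi-negative bundle. At the point $x$, write
$$
\|e_2+ce_1\|^2=\|e_1\|^2\bigl(|c-c^0|^2+\rho^2\bigr).
$$
By (a), we have $c^0\in\F$ and $\beta:=v(\rho)\in\mathbb R$. Put $\Delta_b=\{c\in\F:v(c-c^0)\ge b\}$. We claim that $\Delta_b$ meets $K$ for $b<\beta$, and also for $b=\beta$ if $v|_K$ is quasi-monomial.

Apply Lemma \ref{poly} to $\log\|a_1e_1+a_2e_2\|$ at $a=P\cdot(c,1)$, where $P$ is a high power of $P_1$. We obtain polynomials $G\in k_0[z,T]$ of degree $O(m)$ such that
\begin{equation}\label{disc}
\frac1m\min_Gv(G(c))=\mathrm{const}+\min\{v(c-c^0),\beta\}+O(1/m)
\end{equation}
on a disk centered at $0$ that contains $\Delta_{\beta-1}$.

Let $\beta-1<b<\beta$. Take $c$ with $v(c-c^0)=b$, and $G$ attaining the minimum at $c$. Take $c'\in\Delta_\beta$ whose differences with the roots of $G$ have value at most $\beta$. By \eqref{disc}, $v(G(c'))-v(G(c))\ge m(\beta-b)-O(1)$. Only the roots in $\Delta_b$ contribute to the left-hand side, and each contributes at most $\beta-b$. So $G$ has at least $m/2$ roots in $\Delta_b$ when $m$ is large. In particular, $\Delta_b$ meets $\overline K$.

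If $\Delta_\beta$ does not meet $\overline K$, then $g\mapsto v(g(c^0))$ is a heavy valuation of $K(T)$ for which the supremum $\beta$ is not attained. By Proposition \ref{attain}, this cannot happen when $v|_K$ is quasi-monomial.

Finally, \eqref{disc} shows that $\Delta_b\cap\overline K$ is stable under the decomposition group for $\beta-1<b\le\beta$. Averaging an orbit and using the density of $K$ in its henselization, we obtain the claim.

We now construct the frame inductively. Suppose that $s_1,\dots,s_{i-1}$ have defect at most $\varepsilon$, defined as above with their wedge product. Take a germ $e$ independent of them. At $x$, write $e=e^\perp-\sum c^0_js_j$, where $e^\perp$ is orthogonal to the $s_j$. Put $\hat s_j=\bigwedge_{l\ne j}s_l$, and apply the claim to $e_1=s_j\wedge\hat s_j$ and $e_2=e\wedge\hat s_j$. For this pair,
$$
c^0=c_j^0,\qquad\rho=\frac{\|e^\perp\|\,\|\hat s_j\|}{\|e_1\|}\le e^{\varepsilon t+o(t)}\frac{\|e^\perp\|}{\|s_j\|}.
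$$
We get $c_j\in K$ such that $s_i=e+\sum c_js_j$ satisfies $\|s_i\|\le e^{2\varepsilon t+o(t)}\|e^\perp\|$. After clearing denominators, $s_1,\dots,s_i$ have defect at most $3\varepsilon$. In the quasi-monomial case, the argument works with $\varepsilon=0$.
\end{proof}

Next we replace $u$ by holomorphic data on the slice. By (c), we can rescale $u$ so that
$$
\int_Z|u|_h^2=1,\qquad\int_{x+\Lambda}W(u)\le e^{o(t)}.
$$
Fix a frame, and work on a ball of small fixed radius in the slice. The complex Hessian of $|\zeta|$ is at least $1/(4|\zeta|)$. Apply H\"ormander's estimate to $\dbar\langle u,s_i\rangle$ with the weight $2\varphi_i+\log|\zeta|+|\zeta|$. It gives holomorphic functions $F_i$ with
\begin{equation}\label{hormander}
\int\frac{|\langle u,s_i\rangle-F_i|^2}{|\zeta|}e^{-2\varphi_i}\le e^{o(t)},\qquad\int|F_i|^2e^{-2\varphi_i}\le e^{o(t)}.
\end{equation}
By Cramer's rule, every vector $a$ of $E$ satisfies
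\begin{equation}\label{cramer}
|a|_h\le e^{-\psi}\sum_{i=1}^r|\langle a,s_i\rangle|e^{-\varphi_i}.
\end{equation}

\begin{lemma}\label{qm}
The valuation $v|_K$ is quasi-monomial.
\end{lemma}

\begin{proof}
Take a frame of defect less than $\eta/8$. Let $F$ be the meromorphic section on the slice with $\langle F,s_i\rangle=F_i$. Put
$$
\Omega=\{|\zeta|\le e^{-\eta t},\ \psi\ge-\eta t/4\}\supset Z .
$$
By \eqref{hormander} and \eqref{cramer}, $\int_\Omega|u-F|_h^2\le e^{-\eta t/2+o(t)}$. Hence
\begin{equation}\label{mass}
\int_Z|F|^2_h\ge\frac14,\qquad\int_\Omega|F|_h^2\le e^{o(t)}.
\end{equation}
By Lemma \ref{volume}(1), we can move $x$ within $Z$ so that $|F(x)|_h\ge e^{A(v)t-o(t)}$. We check the hypothesis of Theorem \ref{thm2} for the valuation $v$ of $k(\zeta)$ defined by this $x$.

The metric $e^{2\phi}h$ is identified with $\bigwedge^{r-1}h^\star$, so it is Griffiths semi-negative. Let $\Psi$ be the logarithm of its norm. The section $a=e^{-2\eta t}\det(s_1,\dots,s_r)F$ is holomorphic, is bounded by $e^{-2\eta t+o(t)}$ on a fixed ball, and satisfies
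$$
\log|F|_h=\Psi(\cdot,a)-\varphi_0+2\eta t .
$$
In particular, $-\lim\Psi(x,a(x))/t$ is finite. Fix $N$ exceeding this number and all the $v(\varphi_i)$ by at least $1$. On $\Omega$, the section $a$ agrees up to $O(e^{-Nt})$ with a Taylor polynomial $a^\circ\in\F[\zeta]^r$ of fixed degree.

Let $w$ satisfy $A(w)\le A(v)$, with $\delta=d(v,w)$ small. For large $m$, apply Lemma \ref{poly} to $\Psi,\varphi_0,\dots,\varphi_r$. Among the polynomials for $\Psi$, choose $G$ of least value at $(x,a^\circ(x))$. Then $Q=G(\cdot,a^\circ)\in\F[\zeta]$ has degree $O(m)$.

Apply Lemma \ref{volume}(2), with $\varepsilon<1/2$, to $Q$, to the $\zeta_i$, and to the polynomials for the $\varphi_i$. The resulting set $Z'$ has volume at least $e^{-3t}$. Remove from it the points where one of the functions $\chi_m$ exceeds $e^{7t}$. By (b), these have volume $O(e^{-4t})$.

If $\delta<\eta$, then $|\zeta|\le e^{-\eta t}$ on $Z'$. By Lemma \ref{poly} and \eqref{tilde}, all $x'\in Z'$ satisfy
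\begin{gather*}
|\varphi_i(x')-\varphi_i(x)|\le C(\delta+1/m)t\qquad(0\le i\le r),\\
\Psi(x',a(x'))\ge\Psi(x,a(x))-C(\delta+1/m)t,
\end{gather*}
where $C$ is independent of $w$ and $m$. So, for small $\delta$ and large $m$, we have $Z'\subset\Omega$, and
$$
\log|F|_h\ge\bigl(A(v)-2C(\delta+1/m)\bigr)t-o(t)\quad\text{on }Z'.
$$
Comparing this with \eqref{mass}, we get $A(w)+\varepsilon\ge A(v)-2C(\delta+1/m)$. Let $\varepsilon\to0$ and $m\to\infty$. By Theorem \ref{thm2}, $v$ is quasi-monomial on $k(\zeta)$. This field is algebraic over $K$, so $v|_K$ is quasi-monomial as well.
\end{proof}

\begin{proof}[\indent\sc Proof of Theorem \ref{thm1}]
By Lemmas \ref{frame} and \ref{qm}, there is a frame of defect zero. Construct the $F_i$ for this frame. We have $\psi=o(t)$ on $Z$. So \eqref{hormander} and \eqref{cramer} show that, for some $i$ and $\varphi=\varphi_i$,
$$
\int_Z|F_i|^2e^{-2\varphi}\ge e^{-o(t)}.
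$$
Extend $F_i$ from the slice to a fixed neighborhood of $0$ by (A3). Then (A2) gives $|F_i|\le e^{o(t)}|\I(\varphi)|$ on $Z$. With Lemma \ref{volume}(1), this yields
\begin{equation}\label{critical}
v(\I(\varphi))+A(v)\le v(\varphi).
\end{equation}

On the other hand, by (A1) and (A3) there is $\sigma>0$ such that
$|\I(\varphi)|^2|\I(m\varphi)|^{-2(1+\sigma)/m}$
is integrable near $0$ for every $m$. By Weierstrass division, $R_{\mathfrak p}$ has the same completion as the local ring of $k_0[z]$ at the center of $v$. So by (V), $A(v)$ is also the log discrepancy of $v$ on $\operatorname{Spec}R$. The integrability condition on a log resolution therefore gives
$$
v(\I(\varphi))+A(v)\ge(1+\sigma)\,v(\I(m\varphi))/m .
$$
By \eqref{limit} and \eqref{critical}, we get $v(\varphi)=0$, and then $A(v)\le0$. This contradicts Lemma \ref{volume}(1).
\end{proof}

\begin{proof}[\indent\sc Proof of Corollary \ref{cor1}]
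The operator $\dbar$ is closed, because $h$ is locally bounded below. It is densely defined, because its domain contains the product of any test section in a small chart with any holomorphic function that is $L^2$ for $e^{-2\phi}$.

Let $(g_j)$ be bounded in the graph norm. By the usual Rellich theorem, a subsequence converges almost everywhere. By Theorem \ref{thm1}, applied in coordinate charts, the functions $|g_j|_{h,\omega}$ are bounded in $L^p$ for some $p>2$. Vitali's theorem shows that the subsequence converges in $L^2(h)$.

So the domain of $\dbar$ embeds compactly in $L^2(h)$, and $\dbar^*\dbar$ has compact resolvent. In particular, $\|g\|\le C\|\dbar g\|$ for $g$ orthogonal to $\ker\dbar$. Hence the range of $\dbar$ is closed and equals $(\ker\dbar^*)^\perp$. Applying Theorem \ref{thm1} to the minimal solution gives the $L^p$ estimate.
\end{proof}

\begin{proof}[\indent\sc Proof of Example \ref{ex}]
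Let $E$ have fiber $\{u\in\C^3:u_1+u_2+u_3=0\}$, and put
$$
|u|_h^2=\frac{\sum_j|z_j|^8|u_j|^2}{\sum_{j<l}|z_jz_l|^8}.
$$
The numerator is a Griffiths semi-negative metric of rank two, and the denominator is its determinant. So $h$ is isometric to the dual of that metric, and is Griffiths semi-positive.

Choose smooth functions $\chi_1,\chi_2,\chi_3$ on $\mathbb P^2$ with sum zero, constant near each coordinate point, and with $\chi_j=1$ near the $j$-th one. Put $u_j=z_1z_2z_3\chi_j$ and $f=\dbar u$. The form $f$ vanishes on conical neighborhoods of the axes. Elsewhere $|f|_h^2=O(|z|^{-4})$. So $f\in L^2_{loc}(h)$.

Suppose that $\dbar g=f$ near $0$ with $g\in L^2(h)$. Then $F=u-g$ is holomorphic. Near a nonzero point of the first axis, $g_1=z_1z_2z_3-F_1$ is holomorphic and square integrable against $(|z_2|^8+|z_3|^8)^{-1}$. It therefore vanishes to order at least $3$ along the axis. Hence the coefficient of $z_1z_2z_3$ in $F_1$ is $1$. The same holds for $F_2$ and $F_3$, which contradicts $F_1+F_2+F_3=0$.
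\end{proof}

\end{document}
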